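# Cutoff for bounded-degree Cayley graphs of finite groups of Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $k\ge2$. We prove that simple random walk on the Cayley graph of a finite simple group of Lie type of bounded rank, with $k$ random generators, has cutoff at the earliest time the degree allows. It has the same Gaussian profile as on a Ramanujan graph, and the typical distance in the graph is $\log_{2k-1}|G|+O(\log\log|G|)$. We also prove that every fixed, finitely supported, non-elementary random walk on $\mathrm{SL}_2(\mathbb Z)$ has cutoff modulo $p$ along a set of primes of density one. The main new tool is a sharp bound on the probability that a random walk lies on a hypersurface of exponentially large degree.

## 1. Introduction

For a random walk on a finite group $G$ of order $n$, let $d(t)$ be the total variation distance from uniform after $t$ steps, and let $t_{\rm mix}(\varepsilon)=\min\{t:d(t)\le\varepsilon\}$. A sequence of walks has *cutoff* at time $t_*$ if $t_{\rm mix}(\varepsilon)/t_*\to1$ for every $\varepsilon\in(0,1)$.

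Peres conjectured that lazy random walk on every bounded-degree sequence of vertex-transitive expanders has cutoff (see [LP, Al]). Two basic families of such expanders are random Cayley graphs of groups of Lie type, and Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$ with fixed integer generators. We prove cutoff for the first family, and for the second at almost all primes.

### Previous results

- **Mixing in these families.** Bourgain and Gamburd [BG] proved expansion in $\mathrm{SL}_2(\mathbb F_p)$, both for random generators and for fixed non-elementary generators. Breuillard, Green, Guralnick and Tao [BGGT2] treated random generators in all finite simple groups of Lie type of bounded rank. See [BB] for recent uniform results. Expansion gives mixing time and diameter of order $\log n$, but neither cutoff nor the leading constant.

- **Cutoff under stronger hypotheses.** Lubetzky and Peres [LP] proved cutoff for Ramanujan graphs. Bordenave and Lacoin [BL] treated anisotropic walks under a Ramanujan-type hypothesis. Golubev and Kamber [GK] weakened the Ramanujan condition to Sarnak–Xue density, which they verified for certain Schreier graphs on the projective line. Altschuler [Al] weakened it to long-range expansion. To my knowledge, none of these hypotheses is known for random generators or for general fixed generators.

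- **Many random generators.** Zhu [Z] proved cutoff for every finite group with $k\ge 2^{14}\log n$ random generators, where $\log k=o(\log n)$.

- **Distances.** Random Cayley graphs of $\mathrm{SL}_2(\mathbb F_p)$ have girth at least $(\frac13-o(1))\log_{2k-1}n$ [GHSSV]. On numerical evidence, Rivin and Sardari [RS] predicted that their diameter is asymptotic to $\log_{2k-1}n$.

### New results

By a *group of Lie type* we mean a finite simple group of Lie type, twisted types included, or more generally any central quotient of its simply connected version. An example is $\mathrm{SL}_N(\mathbb F_q)$.

**Theorem 1.** *Fix $k\ge2$. Let $G$ run through groups of Lie type of bounded rank and order $n\to\infty$. Let $g_1,\dots,g_k\in G$ be independent and uniform, and put $L=\log_{2k-1}n$. With probability tending to one, the following hold.*

*(a) For simple random walk with steps $g_1^{\pm1},\dots,g_k^{\pm1}$ and every fixed $s\in\mathbb R$,*
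$$d\Big(\Big\lfloor \frac{k}{k-1}L+s\sqrt L\Big\rfloor\Big)=\mathbb P\Big(\mathcal N(0,1)>\frac{(k-1)^{3/2}}{\sqrt{k(2k-1)}}\,s\Big)+o(1).$$

*(b) In the undirected Cayley graph, all but $o(n)$ vertices are at distance $L+O(\log\log n)$ from the identity. The diameter is at most $2L+O(\log\log n)$.*

*(c) The directed walk with steps $g_1,\dots,g_k$ has $t_{\rm mix}(\varepsilon)=\log_kn+O(\log\log n)$ for every fixed $\varepsilon\in(0,1)$.*

Call a probability measure $\mu$ on a group *non-elementary* if its support is finite and generates a non-amenable subgroup. Symmetry and laziness are not required. Write $\mu^t$ for its convolution powers and $h(\mu)=\lim H(\mu^t)/t$ for its asymptotic entropy.

**Theorem 2.** *Let $\mu$ be a non-elementary measure on $\mathrm{SL}_2(\mathbb Z)$. Along a set of primes of relative density one, the induced walk on $\mathrm{SL}_2(\mathbb F_p)$ has cutoff at time $3\log p/h(\mu)$.*

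For every integer $j\ge1$, this applies to the generators $\left(\begin{smallmatrix}1&\pm j\\0&1\end{smallmatrix}\right)$, $\left(\begin{smallmatrix}1&0\\ \pm j&1\end{smallmatrix}\right)$. These include Selberg's expanders and the thin examples of Bourgain and Gamburd.

Both theorems come from a comparison with the walk on an infinite group $\Gamma$. We use two models of a random homomorphism $\varphi:\Gamma\to G$.

- **Model A.** $\Gamma$ is the free group $F_k$, $G$ is a group of Lie type of rank at most $r$, and $\varphi$ sends the free generators to independent uniform elements.
- **Model B.** $\Gamma=\mathrm{SL}_2(\mathbb Z)$, $Q$ is a large integer, $p$ is a uniform prime in $(Q,2Q]$, $G=\mathrm{SL}_2(\mathbb F_p)$, and $\varphi$ is reduction modulo $p$. Here $n\asymp Q^3$.

For a measure $\mu$ on $\Gamma$, put
$$\Phi_t(x)=\mu^t\{w\in\Gamma:\ \mu^t(w)>1/x\}.$$

**Theorem 3.** *In either model, let $\mu$ be a non-elementary measure on $\Gamma$. There is a constant $C$, depending only on $\mu,k,r$, such that with probability $1-O(1/\log n)$ the walk with step law $\varphi_*\mu$ satisfies, for all $t\ge1$,*
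$$d(t)\ge\Phi_t\Big(\frac n{\log n}\Big)-\frac1{\log n},\qquad d\big(t+\lceil C\log\log n\rceil\big)\le\Phi_t(n)+\frac C{\log n}.$$
*In particular, it has cutoff at time $\log n/h(\mu)$.*

We do not prove Peres's conjecture in general, the predicted value of the diameter, or Theorem 2 for every prime.

### Method

We follow the strategy of Berestycki, Lubetzky, Peres and Sly [BLPS] for random walk on the giant component. One truncates the walk on the infinite cover according to its information content. One then shows that the truncated walk stays spread out in the finite graph until it nearly fills it. A spectral gap finishes the job.

In [BLPS] the middle step uses the independence of the edges. Here there are only $k$ random group elements, or one random prime. The usual estimate for groups over $\mathbb F_q$ says that two words of length $t$ collide with probability $O(t/q)$. This controls about $q$ words, whereas $n\asymp q^D$, where $D$ is the dimension of the algebraic group. We close the gap in two steps.

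1. A hypersurface of degree $\Delta$ contains, up to negligible mass, only about $\Delta^D$ positions of the walk on $\Gamma$ (Section 3).
2. A set of words that imposes independent conditions on polynomials of degree $\Delta\ll q/t$ is mapped almost injectively by $\varphi$ (Section 4).

The first step is the main new ingredient. It intersects translates of a hypersurface and applies Bézout's theorem, as in zero estimates on algebraic groups [P] and escape from subvarieties [EMO]. The sharp exponent comes from Haagerup's inequality. Our use of square roots and rapid decay there is inspired by [O] and [BL].

The second step is a form of the determinant method [BP, HB]. Compare Walsh's theorem that ill-distributed sets are algebraic [W], and the Schwartz–Zippel lemma with multiplicities [DKSS].

These two steps also give the spectral gap, so no product theorem or sum-product estimate is used.

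## 2. Set-up and quoted facts

Constants $C,c>0$ and implied constants depend only on $\mu,k,r$, and may change from line to line. For a nonnegative measure $\nu$, write $|\nu|$ for its mass.

### The algebraic group

In both models we have an algebraically closed field $K$ and a connected closed subgroup $\mathbf G\le \mathrm{SL}_N(K)$ of dimension $D$. We regard $\mathbf G$ as a variety in $K^{N^2}$. The numbers $N$, $D$ and $\deg\mathbf G$ are bounded. Left translations are linear, so they preserve the degrees of polynomials and of subvarieties.

**Model A.** Let $K$ be an uncountable algebraically closed field of the defining characteristic of $G$. By the standard construction [MT], $G$ is a central quotient of the fixed-point group $\hat G=\mathbf G^\sigma$, where $\mathbf G$ is a simple, simply connected Chevalley group. For each root system we fix an embedding in $\mathrm{SL}_N$ over $\mathbb Z$.

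The endomorphism has the form $\sigma=\tau\circ\mathrm{Fr}_q$. Here $\mathrm{Fr}_q$ raises matrix entries to the power $q$, and $\tau$ is the identity, a graph automorphism, or a special isogeny in characteristic 2 or 3. Thus $\sigma$ is given by polynomials of degree $O(q)$, and $|\hat G|\asymp|G|\asymp q^D$. Put $n_0=|G|$.

**Model B.** Take $K=\mathbb C$, $\mathbf G=\mathrm{SL}_2$, $\hat G=G$, $q=Q$ and $n_0=Q^3$.

In both models $n_0$ is deterministic, and
$$n_0\le n\le|\hat G|,\qquad n_0\asymp|\hat G|\asymp q^D .$$
We assume throughout that $q$ is large.

Uniform elements of $\hat G$ project to uniform elements of $G$, and projection increases neither total variation nor graph distance. So, in proving upper bounds, **we let $\varphi$ take values in $\hat G$.**

### An embedding of $\Gamma$

We fix an embedding $\Gamma\le\mathbf G$ with the property
$$\Gamma\cap H\text{ is amenable for every proper Zariski-closed subgroup }H<\mathbf G.\tag{1}$$

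In Model B the inclusion works, because proper closed subgroups of $\mathrm{SL}_2(\mathbb C)$ are virtually solvable.

In Model A we use the following theorem ([BGGT1], completed in [BGGT2, Appendix D]). *A semisimple algebraic group over an uncountable algebraically closed field contains a free subgroup of rank two in which any two non-commuting elements generate a Zariski-dense subgroup.* Embedding $F_k$ in this subgroup makes every intersection in (1) cyclic. This embedding is auxiliary and has nothing to do with $\varphi$.

### Other standard facts

Let $\lambda$ be the left regular representation of $\Gamma$.

**(F1) Rapid decay.** If $f$ is supported in the ball of radius $R$ in $\Gamma$, then $\|\lambda(f)\|\le C(1+R)^{3/2}\|f\|_2$. For free groups this follows from Haagerup's inequality [H]. For $\mathrm{SL}_2(\mathbb Z)$, split $f$ along the cosets of a free subgroup of finite index.

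**(F2) Amenable stabilizers.** If $\Gamma$ acts on a set $\Omega$ with amenable stabilizers, then the representation $\pi$ on $\ell^2(\Omega)$ satisfies $\|\pi(f)\|\le\|\lambda(f)\|$ for all finitely supported $f$ [BHV, Appendices F and G].

**(F3) Kesten's theorem.** A symmetric non-elementary measure $\eta$ has $\|\lambda(\eta)\|<1$ [K].

**(F4) Quasirandomness.** Every nontrivial irreducible complex representation of $\hat G$ has dimension at least $q^\delta$, where $\delta>0$ depends only on the rank [LS].

**(F5) Shannon's theorem for groups.** If $X_t$ has law $\mu^t$, then $-t^{-1}\log\mu^t(X_t)\to h(\mu)$ in probability [KV].

**(F6) Bézout's inequality.** Let $V$ be an irreducible affine variety, and let $P$ be a polynomial of degree at most $\Delta$ that is not identically zero on $V$. The irreducible components of $V\cap\{P=0\}$ have dimension $\dim V-1$, and their degrees sum to at most $\Delta\deg V$.

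## 3. A sharp zero estimate

**Theorem 4.** *Let $t,\Delta\ge1$ be integers and let $0<\kappa\le\frac12$. Let $Z\ne\mathbf G$ be the zero set in $\mathbf G$ of a polynomial of degree at most $\Delta$. There is a set $E\subset\Gamma$ with*
$$|E|\le(t/\kappa)^C\Delta^D,\qquad \mu^t(Z\setminus E)\le(D+1)\kappa .$$

The exponent $D$ is optimal, since any set of fewer than $\Delta^D/D!$ points lies on such a hypersurface.

In this section, *variety* means a nonempty irreducible closed subset of $\mathbf G$. We will surround the position of the walk by a variety that moves with it and is occasionally enlarged. There are at most $D$ enlargements. Bézout's inequality bounds the number of ways to undo them, and the next lemma undoes the motion in between.

**Lemma 5.** *Let $a\in\Gamma$ and a variety $Y$ be independent random variables, each taking finitely many values. Suppose $a$ has word length at most $R$. For every $M\ge1$ there are deterministic sets $\mathcal L(V)\subset\Gamma$, indexed by varieties $V$, such that $|\mathcal L(V)|\le M$ and*
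$$\mathbb P\big(Y\ne\mathbf G,\ a\notin \mathcal L(aY)\big)\le C(1+R)^{3/2}M^{-1/2}.$$

*Proof.* Let $\Omega$ be the set of varieties other than $\mathbf G$. The stabilizer of $V\in\Omega$ under left translation is a proper closed subgroup of $\mathbf G$. By (1), $\Gamma$ acts on $\Omega$ with amenable stabilizers.

Let $\alpha$ be the law of $a$. For $V\in\Omega$, put $\beta(V)=\mathbb P(Y=V)$ and
$$\gamma(V)=\mathbb P(aY=V)=\sum_g\alpha(g)\beta(g^{-1}V).$$
Define $\mathcal L(\mathbf G)=\varnothing$ and
$$\mathcal L(V)=\{g:\ \alpha(g)\beta(g^{-1}V)>\gamma(V)/M\}.$$
This set has at most $M$ elements. The probability in the lemma equals
$$\sum_{V\in\Omega}\ \sum_{g\notin \mathcal L(V)}\alpha(g)\beta(g^{-1}V)\le M^{-1/2}\sum_{V,g}\sqrt{\alpha(g)\beta(g^{-1}V)\gamma(V)}=M^{-1/2}\big\langle\pi(\sqrt\alpha)\sqrt\beta,\sqrt\gamma\big\rangle .$$
Each of $\sqrt\alpha,\sqrt\beta,\sqrt\gamma$ has $\ell^2$ norm at most one. Now apply (F2) and (F1). ∎

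*Proof of Theorem 4.* Let $S=\operatorname{supp}\mu$. Let $s_1,\dots,s_t$ be independent with law $\mu$, and put $X_j=s_j\cdots s_1$, with $X_0=1$. For a variety $Y$ and $0\le j\le t$, define
$$u_j(Y)=\mu^{t-j}\{a:\ aY\subset Z\}.$$
Then $u_t(Y)=\mathbf 1_{\{Y\subset Z\}}$, and
$$u_{j-1}(Y)=\sum_s\mu(s)\,u_j(sY).\tag{2}$$
Call $Y$ *$j$-tight* if $u_j(V)<u_j(Y)-\kappa$ for every variety $V\supsetneq Y$. Give each variety the weight
$$\omega(Y)=(\Delta/\kappa)^{\dim Y}\deg Y .$$
This weight is at least one and is invariant under left translation.

**Step 1: there are few tight varieties.** We claim that for every variety $V$ and all $j,e$,
$$\sum_{\substack{Y\subset V,\ \dim Y=e\\ Y\ j\text{-tight}}}\omega(Y)\le\omega(V).\tag{3}$$

We use induction on $\dim V$. The case $\dim V\le e$ is immediate. Otherwise, let $\mathcal Y$ be any finite family of the varieties in the sum.

Suppose $a$ satisfies $V\not\subset a^{-1}Z$. By (F6), the components of $V\cap a^{-1}Z$ have total weight at most $\kappa\,\omega(V)$. Every $Y\in\mathcal Y$ contained in $a^{-1}Z$ lies in one of these components. Applying the induction hypothesis to them, we get, for every $a$,
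$$\sum_{Y\in\mathcal Y}\omega(Y)\,\mathbf 1\{Y\subset a^{-1}Z,\ V\not\subset a^{-1}Z\}\le\kappa\,\omega(V).$$
Average over $a\sim\mu^{t-j}$. Each indicator has mean $u_j(Y)-u_j(V)>\kappa$. Hence $\sum_{Y\in\mathcal Y}\omega(Y)\le\omega(V)$, which proves (3).

**Step 2: a variety that moves with the walk.** Put $f_j(Y)=u_j(Y)+\kappa\dim Y$. If $Y$ is not $j$-tight, there is a variety $V\supsetneq Y$ with $u_j(V)\ge u_j(Y)-\kappa$. Then $\dim V>\dim Y$, so $f_j(V)\ge f_j(Y)$. Repeating this at most $D$ times, we find a $j$-tight variety $c_j(Y)\supset Y$ with $f_j(c_j(Y))\ge f_j(Y)$.

Fix these choices deterministically, and define
$$Y_0=c_0(\{1\}),\qquad Y_j=c_j(s_jY_{j-1}).$$
The variety $Y_j$ is $j$-tight, contains $X_j$, and depends only on $s_1,\dots,s_j$. Its dimension is nondecreasing in $j$. If $\dim Y_j=\dim Y_{j-1}$, then $Y_j=s_jY_{j-1}$ by irreducibility.

By (2), $\mathbb E f_j(Y_j)\ge\mathbb E f_{j-1}(Y_{j-1})$. Therefore
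$$\mathbb P(Y_t\subset Z)+D\kappa\ \ge\ \mathbb Ef_t(Y_t)\ \ge\ f_0(\{1\})=\mathbb P(X_t\in Z).$$
Since $Y_t\subset Z$ implies $X_t\in Z$, this gives
$$\mathbb P(X_t\in Z,\ Y_t\not\subset Z)\le D\kappa.\tag{4}$$

**Step 3: the set $E$.** For $0\le i\le j\le t$, put $a_{ij}=s_j\cdots s_{i+1}$, with $a_{ii}=1$. This element is independent of $Y_i$ and has length $O(t)$. Apply Lemma 5 to each pair $(a_{ij},Y_i)$, with $M=(t/\kappa)^{C}$ large enough that each failure probability is at most $\kappa/(t+1)^2$. Denote the resulting lists by $\mathcal L_{ij}$.

Let $\mathcal G$ be the event that
$$Y_t\subset Z\quad\text{and}\quad a_{ij}\in \mathcal L_{ij}(a_{ij}Y_i)\ \text{ for all } i\le j .$$
If $Y_t\subset Z$, then no $Y_i$ equals $\mathbf G$. So (4) and a union bound give
$$\mathbb P(\{X_t\in Z\}\setminus\mathcal G)\le(D+1)\kappa .$$
Let $E$ be the set of values taken by $X_t$ on $\mathcal G$. Then $\mu^t(Z\setminus E)\le(D+1)\kappa$.

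**Step 4: counting $E$.** For a variety $Y\ne\mathbf G$, let $E_j(Y)$ be the set of values taken by $X_j$ on $\mathcal G\cap\{Y_j=Y\}$. Put $A=M(1+tD|S|)$. We claim that, for all $j$ and $Y$,
$$|E_j(Y)|\le A^{\dim Y+1}\omega(Y).\tag{5}$$

We use induction on $\dim Y$. Consider an outcome in $\mathcal G$ with $Y_j=Y$. Let $i\le j$ be the first time at which $\dim Y_i=\dim Y$, and write $a=a_{ij}$. No enlargement occurs at times $i+1,\dots,j$, so $Y=aY_i$. Consequently $a\in \mathcal L_{ij}(Y)$.

If $i=0$, then $X_j=a$. This accounts for at most $M$ values, and it is the only case when $\dim Y=0$.

If $i\ge1$, write $s=s_i$ and $Y'=Y_{i-1}$. Then $X_j\in as\,E_{i-1}(Y')$. The variety $Y'$ is $(i-1)$-tight, lies in $(as)^{-1}Y$, and has smaller dimension than $Y$. There are at most $tM|S|$ choices of $(i,a,s)$. For each of them, the induction hypothesis and (3) give
$$\sum_{Y'}|E_{i-1}(Y')|\le A^{\dim Y}\sum_{Y'}\omega(Y')\le DA^{\dim Y}\omega(Y).$$
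Thus $|E_j(Y)|\le M+tM|S|DA^{\dim Y}\omega(Y)$, which proves (5).

Finally, sum (5) with $j=t$ over the $t$-tight varieties $Y\ne\mathbf G$, and use (3) with $V=\mathbf G$:
$$|E|\le DA^D\omega(\mathbf G)=DA^D(\Delta/\kappa)^D\deg\mathbf G\le(t/\kappa)^C\Delta^D.\qquad∎$$

## 4. Independent words rarely collide

For an integer $\Delta\ge1$, let $\mathcal P_\Delta$ be the space of functions on $\mathbf G$ given by polynomials of degree at most $\Delta$. Some $D$ matrix entries are algebraically independent on $\mathbf G$, so
$$m:=\dim\mathcal P_\Delta\ge\Delta^D/D!\,.\tag{6}$$
Fix monomials $P_1,\dots,P_m$ of degree at most $\Delta$ that form a basis of $\mathcal P_\Delta$. Call $I=\{w_1,\dots,w_m\}\subset\Gamma$ a *$\Delta$-basis* if $\det(P_j(w_i))_{i,j}\ne0$. This notion uses the fixed embedding $\Gamma\le\mathbf G$ and does not depend on $\varphi$.

**Lemma 6.** *If $I\subset\operatorname{supp}\mu^t$ is a $\Delta$-basis, then*
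$$\mathbb E\big[m-|\varphi(I)|\big]\le Cm\,t\Delta/q .$$

*Proof in Model B.* The determinant $F=\det(P_j(w_i))$ is a nonzero integer. The entries of each $w_i$ have absolute value at most $e^{Ct}$, and $m\le(\Delta+1)^4$. Hence
$$\log|F|\le\log m!+Cmt\Delta\le C'mt\Delta .$$

Let $z_p=m-|I\bmod p|$. Choose one representative in $I$ of each residue class that occurs, and subtract its row from the rows of the other members of its class. This produces $z_p$ rows divisible by $p$, so $p^{z_p}$ divides $F$. Therefore
$$\sum_{Q<p\le2Q}z_p\log Q\le\log|F| .$$
There are at least $cQ/\log Q$ primes in this range, and the lemma follows.

*Proof in Model A.* For $g\in\mathbf G^k$, let $w(g)$ be the value of the word $w$ at $g$, and set
$$F(g)=\det\big(P_j(w_i(g))\big)_{i,j}.$$
Inversion is polynomial on $\mathrm{SL}_N$, so $F$ is a polynomial of degree at most $Cmt\Delta$. It is nonzero at the tuple that defines the embedding $\Gamma\le\mathbf G$.

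For $g\in\hat G^k$, let $z(g)$ be $m$ minus the number of distinct values $w_i(g)$. The same row operations as above produce $z(g)$ rows of polynomials that vanish at $g$. So $F\in\mathfrak m_g^{z(g)}$, where $\mathfrak m_g$ is the maximal ideal of $g$. We bound $\sum_g z(g)$ by passing a curve through all of $\hat G^k$.

Let $\mathcal W$ be the linear span of the entries of the matrices $\sigma(g_i)-g_i$, $1\le i\le k$, regarded as polynomials in $g$. Its elements have degree at most $Cq$. Their common zero set in $\mathbf G^k$ is the finite set $\hat G^k$.

We construct closed sets $V_0=\mathbf G^k\supset V_1\supset\dots\supset V_{kD-1}$ with these properties:

- $V_l$ contains $\hat G^k$;
- $V_l$ has pure dimension $kD-l$ and total degree $O(q^l)$;
- $F$ does not vanish identically on any component of $V_l$.

Suppose $V_l$ is given and has dimension at least two. All components of $V_l$ and of $V_l\cap\{F=0\}$ have positive dimension, so none lies in $\hat G^k$. Since $K$ is infinite, some $f\in\mathcal W$ vanishes identically on none of these components. Put $V_{l+1}=V_l\cap\{f=0\}$. The first property is clear, and the second follows from (F6). If $F$ vanished on a component of $V_{l+1}$, this would be a component of $V_l\cap\{F=0\}$ on which $f$ vanishes. So the third property holds as well.

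For each $g\in\hat G^k$, choose a component of the curve $V_{kD-1}$ through $g$, and a point above $g$ on its normalization. The pullback of $F$ vanishes there to order at least $z(g)$. On the normalization of a component $\mathcal C$, the function $F$ has at most $\deg F\cdot\deg\mathcal C$ zeros, counted with multiplicity. Hence
$$\sum_{g\in\hat G^k}z(g)\le Cmt\Delta\,q^{kD-1}.$$
Divide by $|\hat G|^k\asymp q^{kD}$. ∎

## 5. The truncated walk and the spectral gap

Call $w\in\Gamma$ *light at time $t$* if $\mu^t(w)\le1/n_0$. Let $\mu^t_{\rm light}$ be the restriction of $\mu^t$ to the light elements. Its mass is $1-\Phi_t(n_0)$.

**Proposition 7.** *Let $t\ge1$ and $0<\kappa\le\frac12$. There is a decomposition $\varphi_*\mu^t_{\rm light}=\nu+\theta$ into nonnegative measures, depending on $\varphi$, such that*
$$\max_x\nu(x)\le\frac{(t/\kappa)^C}{|\hat G|},\qquad\mathbb E|\theta|\le C\kappa .$$

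*Proof.* Let $C_1$ be the exponent in Theorem 4, and put $T=(t/\kappa)^{C_1+1}$. If $q\le T$, then $|\hat G|\le(t/\kappa)^C$ and we can take $\theta=0$. Otherwise, put $\Delta=\lfloor q/T\rfloor\ge q/(2T)$.

Start with the measure $\mu^t_{\rm light}$. As long as the support of the current measure contains a $\Delta$-basis $I$, subtract the largest multiple of $\mathbf 1_I$ that keeps the measure nonnegative. Each subtraction shrinks the support, so the process stops. This gives a deterministic decomposition
$$\mu^t_{\rm light}=\sum_i b_i\mathbf 1_{I_i}+\zeta,\qquad b_i>0,\qquad m\sum_ib_i\le1,$$
in which each $I_i$ is a $\Delta$-basis and $\operatorname{supp}\zeta$ contains none.

The evaluation functionals at the points of $\operatorname{supp}\zeta$ therefore do not span the dual of $\mathcal P_\Delta$. So some nonzero $P\in\mathcal P_\Delta$ vanishes on $\operatorname{supp}\zeta$. Apply Theorem 4 to its zero set. Since $\zeta\le\mu^t$ and $\zeta\le1/n_0$ pointwise,
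$$|\zeta|\le(D+1)\kappa+\frac{(t/\kappa)^{C_1}\Delta^D}{n_0}\le(D+1)\kappa+\frac{C(t/\kappa)^{C_1}}{T^D}\le C\kappa .$$

Define $\nu=\sum_ib_i\mathbf 1_{\varphi(I_i)}$ and $\theta=\varphi_*\mu^t_{\rm light}-\nu$. Both are nonnegative. By (6),
$$\max_x\nu(x)\le\frac1m\le D!\Big(\frac{2T}q\Big)^D\le\frac{(t/\kappa)^C}{|\hat G|}.$$
By Lemma 6,
$$\mathbb E|\theta|=|\zeta|+\sum_ib_i\,\mathbb E\big[m-|\varphi(I_i)|\big]\le C\kappa+\frac{Ct}{T}\le C'\kappa.\qquad∎$$

For a measure $\nu$ on $\hat G$, let $\|\nu\|_0$ be the operator norm of convolution by $\nu$ on the mean-zero functions in $\ell^2(\hat G)$. The spectral gap below is essentially known [BG, BGGT2]. We deduce it from Proposition 7 by the multiplicity argument of Sarnak and Xue [SX].

**Proposition 8.** *There are an integer $b\ge1$ and a constant $\rho\in(0,1)$, depending only on $\mu$, such that $\max_w\mu^t(w)\le\rho^{\lfloor t/b\rfloor}$ for all $t$. Moreover, $\|\varphi_*\mu^b\|_0\le1-c$ with probability $1-O(q^{-c})$.*

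*Proof.* Let $S=\operatorname{supp}\mu$, and let $H_b$ be the group generated by $\{x^{-1}y:x,y\in S^b\}$. We first show that some $H_b$ is non-amenable.

Fix $s\in S$. We have $H_b\subset H_{b+1}$ and $s^{-1}H_bs\subset H_{b+1}$. Suppose every $H_b$ is amenable. Then $H=\bigcup_bH_b$ is amenable, and so is the increasing union $H'=\bigcup_{j\ge0}s^jHs^{-j}$. The element $s$ normalizes $H'$, so $\langle s\rangle H'$ is an amenable group. It contains $S$, because $S\subset sH_1$. This contradicts the assumption on $\mu$.

Choose $b$ with $H_b$ non-amenable. Let $\eta$ be the law of $x^{-1}y$, where $x,y$ are independent with law $\mu^b$. By (F3),
$$\rho:=\|\lambda(\mu^b)\|=\|\lambda(\eta)\|^{1/2}<1 .$$
This gives the bound on $\mu^t(w)$, and also $\max_w\eta^t(w)\le\rho^{2t}$.

Apply Proposition 7 to $\eta$, with $t=\lceil\log n_0/\log(\rho^{-2})\rceil$ and $\kappa=q^{-2\xi}$, where $\xi>0$ is a small constant. Every element is light at this time, so $\varphi_*\eta^t=\nu+\theta$. By Markov's inequality, $|\theta|\le q^{-\xi}$ with probability $1-O(q^{-\xi})$. By Plancherel's formula and (F4),
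$$\|\nu\|_0^2\le q^{-\delta}|\hat G|\sum_x\nu(x)^2\le q^{-\delta}(t/\kappa)^C\le q^{-2\xi},$$
provided $\xi$ is small enough. As $\eta$ is symmetric, we obtain
$$\|\varphi_*\mu^b\|_0^{2t}=\|\varphi_*\eta^t\|_0\le2q^{-\xi}.$$
Since $t=O(\log q)$, the proposition follows. ∎

## 6. Proofs of the main theorems

Let $U$ be the uniform measure on $\hat G$, and assume the spectral gap of Proposition 8. If $\nu\ge0$, $|\nu|\le1$ and $\nu\le B/|\hat G|$ pointwise, then Cauchy–Schwarz gives, for every integer $v\ge0$,
$$\big\|(\varphi_*\mu^v)*\nu-|\nu|U\big\|_1\le|\hat G|^{1/2}\|\nu\|_2\,(1-c)^{\lfloor v/b\rfloor}\le\sqrt B\,(1-c)^{\lfloor v/b\rfloor}.\tag{7}$$

**Proof of Theorem 3.** The set $\{w:\mu^t(w)>1/x\}$ has fewer than $x$ elements. Its image in $G$ has uniform measure at most $x/n$, and the walk lies in it at time $t$ with probability at least $\Phi_t(x)$. Taking $x=n/\log n$ gives the lower bound, for every $\varphi$.

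For the upper bound, use Proposition 8 to choose $t_0=O(\log q)$ with $\Phi_{t_0}(n_0)=0$. Apply Proposition 7 with $\kappa=(\log q)^{-3}$ at each time $t\le t_0$. By Markov's inequality and a union bound, with probability $1-O(1/\log q)$ all the resulting measures $\theta$ have mass at most $1/\log q$, and the spectral gap holds.

On this event, for each $t\le t_0$, we can write $\varphi_*\mu^t=\nu+\theta'$ with $\nu,\theta'\ge0$ and
$$\nu\le\frac{(\log q)^C}{|\hat G|},\qquad|\theta'|\le\Phi_t(n_0)+\frac1{\log q}.$$
Take $v=\lceil C\log\log n\rceil$ with $C$ large. Then (7) gives
$$d(t+v)\le\Phi_t(n_0)+\frac2{\log q}.$$
This also holds for $t>t_0$, because $d$ is nonincreasing and $\Phi_{t_0}(n_0)=0$. Since $\Phi_t(n_0)\le\Phi_t(n)$, the upper bound follows.

Finally, Proposition 8 implies $h(\mu)\ge b^{-1}\log(1/\rho)>0$. Fix $\varepsilon\in(0,1)$. By (F5), $\Phi_t(n/\log n)\to1$ when $t\sim(1-\varepsilon)\log n/h(\mu)$, and $\Phi_t(n)\to0$ when $t\sim(1+\varepsilon)\log n/h(\mu)$. This proves cutoff. ∎

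**Proof of Theorem 2.** Apply Theorem 3 in Model B with $Q=2^j$. Its inequalities fail for a proportion $O(1/j)$ of the primes in $(2^j,2^{j+1}]$. The remaining primes have relative density one, and $\log|\mathrm{SL}_2(\mathbb F_p)|\sim3\log p$. ∎

**Proof of Theorem 1.**

(a) Let $\mu$ be uniform on the free generators of $F_k$ and their inverses, and let $X_t$ be the corresponding walk. Let $\Sigma_\ell$ be the sphere of radius $\ell$ in $F_k$, which has $2k(2k-1)^{\ell-1}$ elements for $\ell\ge1$. The measure $\mu^t$ is constant on spheres. The spheres with $\mu^t(\Sigma_\ell)<t^{-2}$ have total mass $O(1/t)$. So, with probability $1-O(1/t)$,
$$-\log\mu^t(X_t)=|X_t|\log(2k-1)+O(\log t).$$
The length $|X_t|$ is a biased nearest-neighbour walk reflected at zero. It satisfies a central limit theorem with drift $(k-1)/k$ and variance $(2k-1)/k^2$ per step. Hence, for $t=\frac k{k-1}L+s\sqrt L+O(\log\log n)$, both $\Phi_t(n)$ and $\Phi_t(n/\log n)$ tend to the Gaussian probability in (a). Now apply Theorem 3.

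(b) Keep the same $\mu$, and put $\ell=\lceil L\rceil$. Then $|\Sigma_\ell|\ge n=n_0$, so the elements of $\Sigma_\ell$ are light at all times. The walk visits $\Sigma_\ell$ by time $C\ell$ with probability at least $\frac12$. So there is a time $t\le C\ell$ with $\mu^t(\Sigma_\ell)\ge c/\ell$.

Apply Proposition 7 at this time, with $\kappa=\ell^{-3}$. With probability $1-O(1/\ell)$ we have $|\theta|\le\ell^{-2}$. In that case $\nu(\varphi(\Sigma_\ell))\ge c/(2\ell)$, and so
$$|\varphi(\Sigma_\ell)|\ge|\hat G|/(\log q)^{C}.$$
Apply (7) to the uniform measure on $\varphi(\Sigma_\ell)$. It shows that the ball of radius $\ell+O(\log\log n)$ contains a proportion $1-o(1)$ of $\hat G$. The same then holds in $G$.

On the other hand, the ball of radius $L-\log\log n$ has $o(n)$ elements, by counting words. This proves the statement on typical distances. Two balls that each contain more than half of the vertices must meet, which gives the diameter bound.

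(c) Let $\mu$ be uniform on the free generators of $F_k$. Then $\mu^t$ is uniform on $k^t$ words, so $\Phi_t(x)=\mathbf 1_{\{k^t<x\}}$. The claim follows from Theorem 3. ∎
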